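\documentclass[a4paper,11pt]{amsart}

\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\newfont{\cyr}{wncyr10 scaled 1100}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ass}[defi]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\fr}{\mathfrak}
\newcommand{\cl}{\mathcal}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
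\newcommand{\M}{\mathrm{M}}
\newcommand{\Sha}{\mbox{\cyr{X}}}

\begin{document}

\title[On the non-vanishing of Heegner points]{On the non-vanishing of Heegner points over ring class fields of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G05, 11G18, 11G40}
\keywords{elliptic curves, Heegner points, Birch and Swinnerton-Dyer conjecture}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$, and let $K/F$ be a CM extension satisfying the generalized Heegner hypothesis. We prove that, for all primes $\fl$ of $F$ outside a set of density zero, \emph{every} ring class character $\chi$ of conductor $\fl$ and order at least $\Nm\fl^{1/2+\varepsilon}$ has a non-torsion Heegner point. Thus $L_K(E,\chi,s)$ has a simple zero at $s=1$, the $\chi$-part of the Mordell--Weil group has rank one and the $\chi$-part of the Shafarevich--Tate group is finite. It follows that, for almost all $\fl$, the algebraic and the analytic rank of $E$ over the ring class field $H_\fl$ are both $[H_\fl:K]+O(\Nm\fl^{1/2+\varepsilon})$. The proof uses no moments of $L$-functions. We show that the Heegner point is congruent, at a prime above $\fl$, to a Taylor coefficient of a modular form at a CM point, and then count the prime divisors of these coefficients.
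\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field, let $E_{/F}$ be a modular elliptic curve which has conductor $\fr n$ and no complex multiplication, and let $K/F$ be a totally imaginary quadratic extension whose relative discriminant $\fr d$ is coprime to $\fr n$. Write
\[ \fr n=\fr n^+\fr n^-, \]
with $\fr n^+$ collecting the primes that split in $K$ and $\fr n^-$ those that remain inert. We work throughout under

\begin{ass} \label{ass1}
The ideal $\fr n^-$ is a product of distinct primes, whose number is congruent to $[F:\Q]-1$ modulo $2$.
\end{ass}

For an ideal $\fr c$ of $\cl O_F$ put $\cl O_{\fr c}:=\cl O_F+\fr c\cl O_K$ and
\[ G_{\fr c}:=\widehat K^\times\big/K^\times\widehat F^\times\widehat{\cl O}_{\fr c}^\times. \]
Class field theory identifies $G_{\fr c}$ with the Galois group of an abelian extension $H_{\fr c}/K$, which is the usual ring class field when $F=\Q$. Characters of the groups $G_{\fr c}$ are called \emph{ring class characters}. If $\chi$ is a character of $G_{\fr c}$, write $E(H_{\fr c})^\chi$ for the $\chi$-eigenspace of $E(H_{\fr c})\otimes\C$ and set $\Sha(E/H_{\fr c})^\chi:=\Sha(E/H_{\fr c})\otimes_{\Z[G_{\fr c}]}\Z[\chi]$.

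The arithmetic of these $\chi$-parts is well understood \emph{provided that} the twisted $L$-function $L_K(E,\chi,s)$ vanishes at $s=1$ to the least order allowed by its sign. For sign $+1$ and $F=\Q$ this is work of Bertolini and Darmon (\cite{BD2}) and of Longo and Vigni (\cite{LV}); for sign $-1$ it is work of Bertolini and Darmon (\cite{BD1}) and of Nekov\'a\v{r} (\cite{Ne}). What remains is to decide for which $\chi$ the proviso holds. Under Assumption \ref{ass1} the sign is $-1$ whenever $\fr c$ is prime to $\fr n$, and one expects that, with rare exceptions,
\begin{equation} \label{rank-one}
\ord_{s=1}L_K(E,\chi,s)=\dim_\C E(H_{\fr c})^\chi=1,\qquad\#\Sha(E/H_{\fr c})^\chi<\infty.
\end{equation}
We prove the following

\begin{teo} \label{main}
There is a constant $C=C(E,K)$ with the following property. Let $M\geq1$ and $X\geq3$. For all but at most
\[ CM^2(\log X)^4 \]
primes $\fl$ of $F$ with $\Nm\fl\leq X$, assertion \eqref{rank-one} holds for every ring class character $\chi$ of conductor $\fl$ and order at least $\Nm\fl/M$.
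\end{teo}

No condition is imposed on the rank of $E$ over $K$, on the splitting of $\fl$ in $K$ or on the reduction of $E$ at $\fl$. For $0<\varepsilon<1/2$, the choice $M=X^{1/2-\varepsilon}$ gives \eqref{rank-one} for \emph{all} characters of conductor $\fl$ and order at least $\Nm\fl^{1/2+\varepsilon}$, with $O\bigl(X^{1-2\varepsilon}(\log X)^4\bigr)$ exceptional primes up to $X$.

Non-vanishing results for Heegner points had been proved
\begin{itemize}
\item for conductors that are high powers of a \emph{fixed} prime, by Cornut and Vatsal (\cite{Co}, \cite{Va}, \cite{CV}) and by Aflalo and Nekov\'a\v{r} (\cite{AN}), in response to a conjecture of Mazur (see \cite{Zh} for recent work on strengthenings of it);
\item for the points themselves, rather than their $\chi$-components, by Nekov\'a\v{r} and Schappacher (\cite{NS});
\item for a growing number of unspecified characters of bounded conductor as $K$ varies, by Michel and Venkatesh (\cite{MV}), Templier (\cite{Te}) and Burungale and Tian (\cite{BT}).
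\end{itemize}
The closest analogue of Theorem \ref{main} is Chinta's theorem (\cite{Ch}) that $L(E,\chi,1)\neq0$ for $E_{/\Q}$ and Dirichlet characters $\chi$ of large prime conductor $\ell$ and order at least $\ell^{7/8+\varepsilon}$. It is proved by averaging over the Galois orbit of $\chi$. In our setting the orbit may have only about $\Nm\fl^{1/2}$ elements while the $L$-functions have conductor about $\Nm\fl^4$, which is far outside the range where such averages can be evaluated. We know of no comparable result in the literature, even for $F=\Q$.

Theorem \ref{main} has two consequences that we wish to record. The first one determines the rank of $E$ over $H_\fl$ up to a square-root error.

\begin{teo} \label{rank-intro}
Let $0<\varepsilon<1/2$. For all but $O_\varepsilon(X^{1-\varepsilon})$ primes $\fl$ with $\Nm\fl\leq X$, both $\rank E(H_\fl)$ and $\ord_{s=1}L(E/H_\fl,s)$ are equal to
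\[ [H_\fl:K]+O_\varepsilon\bigl(\Nm\fl^{1/2+\varepsilon}\bigr). \]
\end{teo}

The second one, which comes out of the proof, is a form of Mazur's conjecture in which no layer of the ring class tower has to be excluded.

\begin{teo} \label{tower-intro}
Let $0<\varepsilon<1/2$. For all primes $\fl$ outside a set of density zero, assertion \eqref{rank-one} holds for every ring class character of $\fl$-power conductor such that the prime-to-$\Nm\fl$ part of its order is at least $\Nm\fl^{1/2+\varepsilon}$.
\end{teo}

Let us outline the method. The Heegner points of conductor $\fl$ cluster $\fl$-adically around those of conductor $1$, and inertia permutes each cluster like a group of rotations. If $\chi$ restricts to the $j$-th power of the rotation character, then the $\chi$-component of the Heegner point detects, modulo a prime above $\fl$, a combination $\cl L(\eta)$ of the $j$-th Taylor coefficients of the modular parametrization at the points of conductor $1$ (Theorem \ref{rec-law}). Here $\eta$ is an unramified Hecke character of infinity type $j$. When $\chi$ has order at least $\Nm\fl/M$, Galois conjugation brings $j$ down to roughly $M$. The decisive point is that \emph{the algebraic numbers $\cl L(\eta)$ do not depend on $\fl$}. Very few of them vanish, and each of the others has $O(j)$ prime divisors. Summing over $j$ accounts for the factor $M^2$.

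The congruence is modelled on Kummer's logarithmic derivatives of cyclotomic units and on their elliptic counterpart due to Coates and Wiles (\cite{CW}). At split primes it mirrors the $p$-adic Waldspurger formulas of \cite{BDP}, \cite{CH} and \cite{LZZ}, which underlie the congruences between Heegner points studied by Kriz and Li (\cite{KL}); our proof is direct and also covers inert primes. Comparing characters of finite order with characters of non-zero infinity type goes back to Greenberg (\cite{Gr}), and the $p$-adic interpolation of expansions at CM points on Shimura curves to Mori (\cite{Mo}). Our appeal to Ratner's theorem is an archimedean version of the one made by Vatsal and Cornut.

The method has definite limits. It says nothing about characters of order below $\Nm\fl^{1/2}$, and it does not show that the exceptional set of primes is finite. Nor does it apply to the sign $+1$ setting of \cite{LV}, where the Shimura curve is replaced by a finite set.

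\vskip 2mm

\noindent\emph{Notation and conventions.} All number fields lie in $\bar\Q\subset\C$; in particular, $F$ has a distinguished real place. We write $\widehat A:=A\otimes\widehat\Z$. If $g$ is a finite id\`ele and $\fl$ is a prime of $F$ then $g=g_\fl g^\fl$, with $g^\fl$ trivial at $\fl$ and $g_\fl$ trivial elsewhere. The trace of Frobenius of $E$ at a prime $\fr q\nmid\fr n$ is $a_{\fr q}$. Implied constants may depend on $E$, $K$ and the auxiliary choices made in Sections \ref{GZ-sec} and \ref{taylor-sec}, but never on $\fl$.

\section{Heegner points and the Gross--Zagier formula} \label{GZ-sec}

Let $B$ be the quaternion algebra over $F$ ramified at the primes dividing $\fr n^-$ and at all real places but the distinguished one. Fix an embedding $K\subset B$, an Eichler order $R$ of level $\fr n^+$ with $R\cap K=\cl O_K$ and an isomorphism $B\otimes_F\R\simeq\M_2(\R)$. Let $\tau$ be the fixed point of $K^\times$ in the upper half plane $\cl H$. For a compact open subgroup $V\subset\widehat B^\times$ let $Y_V$ be the Shimura curve over $F$ with
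\[ Y_V(\C)=B^\times\big\backslash(\C-\R)\times\widehat B^\times\big/V. \]
The group $\widehat B^\times$ acts on the right on the projective system $(Y_V)_V$ by morphisms defined over $F$.

Put $U:=\widehat R^\times$. By modularity and the Jacquet--Langlands correspondence there is a non-constant $\widehat F^\times$-invariant morphism $\phi:Y_U\rightarrow E$ over $F$, normalized by means of the Hodge class as in \cite{YZZ}, such that $T_{\fr q}\phi=a_{\fr q}\phi$ up to torsion for all $\fr q\nmid\fr n$. Set $\phi_g(y):=\phi(yg)$ for $g\in\widehat B^\times$, and fix a non-zero invariant differential $\omega$ on $E$. The differentials $\phi_g^*\omega$ span an irreducible representation $\pi=\otimes\pi_{\fr q}$ of $\widehat B^\times$, and $\pi_{\fr q}$ is unramified and infinite-dimensional for $\fr q\nmid\fr n$.

Let $\fl\nmid\fr n\fr d$ be a prime. Choose $\gamma_0=1,\gamma_1,\gamma_2,\dots$ in $B_\fl^\times$ so that the maximal orders $\gamma_nR_\fl\gamma_n^{-1}$ form a half-line in the Bruhat--Tits tree and the $n$-th of them meets $K_\fl$ in the order of conductor $\fl^n$. By Shimura's reciprocity law, the points $\phi([\tau,t\gamma_n])$ with $t\in G_{\fl^n}$ belong to $E(H_{\fl^n})$, and the Galois action on them is by translation on $t$. For $\chi$ of conductor $\fl^n$ define
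\[ P_\chi:=\sum_{t\in G_{\fl^n}}\phi([\tau,t\gamma_n])\otimes\chi(t)^{-1}\in E(H_{\fl^n})\otimes\Z[\chi]. \]
Whether $P_\chi$ is torsion depends only on the Galois conjugacy class of $\chi$.

\begin{teo} \label{GZK}
If $P_\chi$ is not torsion then \eqref{rank-one} holds for $\chi$.
\end{teo}

\begin{proof} The N\'eron--Tate height of $P_\chi$ is non-zero, so $L'_K(E,\chi,1)\neq0$ by the Gross--Zagier formula of \cite[Theorem 1.2]{YZZ}. As $E$ has no complex multiplication, the other assertions are the main theorem of \cite{Ne}. The normalization of the reciprocity map is immaterial, because complex conjugation exchanges $\chi$ and $\chi^{-1}$. \end{proof}

\section{Taylor coefficients at a CM point} \label{taylor-sec}

\subsection{The linearizing coordinate}

Set $\cl T:=\widehat K^\times/\widehat F^\times\widehat{\cl O}_K^\times$ and $h:=\#G_1$. Choose representatives $t_1,\dots,t_h\in\widehat K^\times$ for $G_1=\cl T/K^\times$, each with almost all components equal to $1$. Fix a principal congruence subgroup $V_0\subset U$, of level an integer $\geq3$, so small that all the $\phi_{t_i}$ factor through $Y_{V_0}$ and that every geometric component of $Y_{V_0}$ has genus at least $2$ and is uniformized by $\cl H$ without ramification.

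Let $x:=[\tau,1]$, and let $z$ be a rational function over $\bar\Q$ which is a local parameter at $x$ on the component of $Y_{V_0}$ through $x$. The curves $Y_V$ with $V\subset V_0$ all have the same completed local ring $\bar\Q[[z]]$ at $x$. The subgroup $K^\times$ of $\widehat B^\times$ fixes $x$, so it acts on this ring.

We use $\tau'\mapsto[\tau',1]$ as a chart near $x$ and put
\[ w:=\Omega\cdot\frac{\tau'-\tau}{\tau'-\bar\tau}, \]
with $\Omega\in\C^\times$ chosen so that $w=z+O(z^2)$. Since $[\tau',1]\alpha=[\alpha^{-1}\tau',1]$ for $\alpha\in K^\times$, we have
\begin{equation} \label{linear}
w\circ\alpha=\lambda(\alpha)w,\qquad\lambda(\alpha)=(\alpha/\bar\alpha)^{\pm1},
\end{equation}
the sign being independent of $\alpha$. For $t\in\cl T$ write
\[ I_t(w):=\int_\tau^{\tau'}\phi_t^*\omega=\sum_{j\geq1}b_j(t)w^j. \]
Then
\begin{equation} \label{equivariance}
I_{\alpha t}(w)=I_t\bigl(\lambda(\alpha)w\bigr),\qquad b_j(\alpha t)=\lambda(\alpha)^jb_j(t).
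\end{equation}

\begin{lemma} \label{size-lemma}
The series $w$ lies in $\bar\Q[[z]]$. There are a number field $L$ and an integer $A\geq2$ such that, for all $i$ and $j$, the number $A^jj!\,b_j(t_i)$ belongs to $\cl O_L$ and all its conjugates have absolute value at most $(Aj)^{Aj}$.
\end{lemma}

\begin{proof} If $\lambda(\alpha)$ is not a root of unity then \eqref{linear} determines the coefficients of $w$ recursively from those of $z\circ\alpha\in\bar\Q[[z]]$. This proves the first claim.

The Schwarzian derivative $Q:=\{w,z\}$ is unchanged by M\"obius transformations of $w$, so it is a rational function on our component. It is regular at $x$ and has algebraic Taylor coefficients there, hence it is defined over $\bar\Q$. Let $u_1,\dots,u_s$ be coordinates, over $\bar\Q$, on an affine neighbourhood of $x$ on which $Q$ is regular and $dz$ has no zeros or poles. Denote $d/dw$ by a prime and put $v:=z'$, $r:=v'/v$. The identity $\{z,w\}=-Qv^2$ gives
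\[ u_a'=v\,\frac{du_a}{dz},\qquad v'=vr,\qquad r'=\frac{r^2}2-Qv^2,\qquad I_{t_i}'=v\,\frac{\phi_{t_i}^*\omega}{dz}. \]
All right-hand sides are polynomials over a number field in $u_1,\dots,u_s,v,r$, and these functions take algebraic values at $w=0$. By induction, the $j$-th derivative of $I_{t_i}$ is a polynomial of degree $O(j)$ in the same functions. For a suitable integer $A_0$, its coefficients have common denominator $A_0^j$ and the sum of their absolute values at any archimedean place is at most $(A_0j)^j$. Now set $w=0$. \end{proof}

\subsection{The numbers $\cl L(\eta)$}

A character $\eta:\cl T\rightarrow\bar\Q^\times$ has \emph{type $j$} if $\eta(\alpha)=\lambda(\alpha)^j$ for all $\alpha\in K^\times$. The map $\lambda$ embeds the kernel of $K^\times/F^\times\rightarrow\cl T$ into the group $\mu_K$ of roots of unity of $K$. There are $h$ characters of type $j$ if $\lambda^j$ is trivial on this kernel, and none otherwise. For $\eta$ of type $j\geq1$ define
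\[ \cl L(\eta):=\sum_{i=1}^h\eta(t_i)^{-1}b_j(t_i)\in\bar\Q. \]
Say that a rational prime $\ell$ \emph{divides} $\cl L(\eta)$ if $|\iota(\cl L(\eta))|<1$ for some embedding $\iota:\bar\Q\hookrightarrow\C_\ell$.

\begin{prop} \label{divisors-prop}
If $\eta$ has type $j\geq1$ and $\cl L(\eta)\neq0$ then $\cl L(\eta)$ has $O(j)$ prime divisors.
\end{prop}

\begin{proof} Choose $\alpha_i\in K^\times$ with $t_i^h=\alpha_i$ in $\cl T$. Then $\eta(t_i)^h=\lambda(\alpha_i)^j$. So $\eta(t_i)^{-1}$ has bounded degree, its conjugates have absolute value $1$, and it becomes integral on multiplication by the $j$-th power of a fixed integer. By Lemma \ref{size-lemma}, there is an integer $A_1$ such that $A_1^jj!\,\cl L(\eta)$ is a non-zero algebraic integer whose norm $n\in\Z$ satisfies $\log|n|=O(j\log2j)$. Every prime divisor of $\cl L(\eta)$ divides $n$. If there are $k$ of them then $k!\leq|n|$, whence $k=O(j)$. \end{proof}

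\section{Reduction of Shimura curves} \label{reduction-sec}

\subsection{Choice of $\fl$}

Let $\fl$ be a prime of $F$, of norm $q$ and residue characteristic $\ell$. We fix an embedding $\bar\Q\hookrightarrow\C_\ell$ inducing $\fl$ and drop it from the notation. Let $\W\subset\C_\ell$ be the completed ring of integers of the maximal unramified extension of $\Q_\ell$.

\begin{ass} \label{ass2}
The prime $\fl$ is such that
\begin{enumerate}
\item $\fl\nmid\fr n$, $\ell\nmid6h\cdot\#\mu_K$ and $\ell$ is unramified in $K$;
\item $\ell$ is prime to the level of $V_0$, the $t_i$ are trivial at $\fl$ and $\omega$ is a N\'eron differential at $\fl$;
\item $E(K^{\rm ab})$ has no point of order $\ell$.
\end{enumerate}
\end{ass}

This excludes only finitely many $\fl$; for the last condition, use Serre's open image theorem (\cite{Se1}). Let $Y^{(\fl)}$ be the projective limit of the curves $Y_V$ with $V=U_\fl V^\fl\subset V_0$. Id\`eles trivial at $\fl$ act on it, and so does $F_\fl^\times$.

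\begin{teo} \label{carayol}
The curves $Y_V$ with $V=U_\fl V^\fl\subset V_0$ have smooth models over $\cl O_{F,\fl}$, to which the above actions extend. The transition maps are finite \'etale and CM points extend to integral points. Moreover:
\begin{enumerate}
\item there are an element $\sigma$ of the decomposition group of $\Gal(\bar\Q/F)$ at $\fl$ and an element $c\in F_\fl^\times$ such that the points $x$ and
\[ y:=\sigma([\tau,\gamma_1])c \]
of $Y^{(\fl)}$ have the same reduction $\bar x$;
\item if $q=\ell$ and $\fl$ splits in $K$ then the formal neighbourhood of $\bar x$ over $\W$ can be identified with $\widehat{\mathbb G}_m$ in such a way that the id\`eles fixing $\bar x$ act by group automorphisms.
\end{enumerate}
\end{teo}

\begin{proof} See \cite{Ca}, and \cite{KM} for modular curves. Part $1$ is the Eichler--Shimura congruence relation: at each level, up to the action of the centre, one of the two reductions is the image of the other under Frobenius, and one of these two alternatives holds at a cofinal set of levels. Part $2$ is Serre--Tate theory (\cite{Ka}, \cite[\S 6]{Ca}, \cite[\S 2]{LZZ}): the formal neighbourhood is the deformation space of an ordinary $\ell$-divisible group of height two.

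In the compact case the models are constructed for $V^\fl$ small enough, and one reaches every $V\subset V_0$ by taking quotients. Indeed, a finite group acting freely on the generic fiber of a smooth proper curve of genus at least $2$ also acts freely on the special fiber. \end{proof}

A curve of positive genus has at most one smooth proper model. So, for almost all $\fl$, the model of $Y_{V_0}$ above is the one obtained by spreading out, and $z$ is a local parameter along the section $x$. \emph{We add this to Assumption \ref{ass2}.} The completed local ring over $\W$ at $\bar x$ is then $\W[[z]]$ at every level, and $x$ is the point $z=0$.

\subsection{Rotations of the residue disc}

Let $K_{(\fl)}^\times$ be the group of elements of $K^\times$ that are units above $\fl$. It surjects onto
\[ \Delta:=(\cl O_K/\fl\cl O_K)^\times\big/(\cl O_F/\fl)^\times, \]
a cyclic group whose order $e$ is $q-1$ or $q+1$ according as $\fl$ is split or inert. The reduction of $\lambda$ is an injective character $\Delta\rightarrow(\W/\ell\W)^\times$. Fix $\alpha_0\in K_{(\fl)}^\times$ mapping to a generator of $\Delta$.

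If $\alpha\in K_{(\fl)}^\times$ then $\alpha_\fl\in U_\fl$. Hence $\alpha^\fl$ fixes $x\in Y^{(\fl)}$ and induces an automorphism of $\W[[z]]$, given by the series $z\circ\alpha$ of Section \ref{taylor-sec}.

\begin{lemma} \label{integral-lemma}
The coefficients of $z,z^2,\dots,z^e$ in $w$ belong to $\W$.
\end{lemma}

\begin{proof} In the recursion given by \eqref{linear} for $\alpha=\alpha_0$, the coefficient of $z^k$ is obtained by dividing by $\lambda(\alpha_0)^k-\lambda(\alpha_0)$. This is a unit for $2\leq k\leq e$. \end{proof}

Let $\cl V$ be the ring of integers in the unique extension of degree $e$ of $\W[1/\ell]$, and let $\fr m$ be its maximal ideal, so that $\fr m^e=\ell\cl V$.

\begin{prop} \label{uniformizer-prop}
The coordinate $z(y)$ is a uniformizer of $\cl V$.
\end{prop}

\begin{proof} By the reciprocity law, inertia acts on $[\tau,\gamma_1]$ through $\Delta$. So this point and $y$ are rational over $\cl V$, and $z(y)\in\fr m$.

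We claim that $y\alpha^\fl=y$ if and only if $\alpha\in K_{(\fl)}^\times$ is trivial in $\Delta$. Since $\sigma$ and $c$ commute with $\alpha^\fl$, it suffices to check this for $[\tau,\gamma_1]$. We have $[\tau,\gamma_1]\alpha^\fl=[\tau,\alpha_\fl^{-1}\gamma_1]$, and $K_\fl^\times\cap\gamma_1U_\fl\gamma_1^{-1}$ is the unit group of the order of conductor $\fl$. This gives one implication. Conversely, if the two points agree then $\kappa\alpha_\fl^{-1}\gamma_1\in\gamma_1V_0$ for some $\kappa\in K^\times$. Such a $\kappa$ is a unit above $\fl$, so $\kappa\in V_0$. The uniformization being unramified at $x$, we get $\kappa\in F^\times$, and $\alpha$ is trivial in $\Delta$.

The orbit of $y$ therefore consists of $e$ points. Their coordinates are non-zero and have the same absolute value, because automorphisms of $\W[[z]]$ fixing the origin preserve $|z|$. Choose $\beta\in K_{(\fl)}^\times$ with $\beta\equiv1\pmod\fl$ and $|\lambda(\beta)-1|=|\ell|$. The series $(z\circ\beta-z)/z\in\W[[z]]$ has constant term $\lambda(\beta)-1$ and vanishes at all $e$ points. Thus $|\ell|\leq|z(y)|^e$, as required. \end{proof}

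\section{Non-vanishing of the numbers $\cl L(\eta)$} \label{nonvanishing-sec}

\subsection{Arithmetic progressions}

The group $\cl T$ is the direct sum of one copy of $\Z$ for each prime split in $K$ and one copy of $\Z/2\Z$ for each prime dividing $\fr d$. Let $\cl T_0$ be its torsion subgroup.

\begin{lemma} \label{genus-lemma}
The functions $I_t$ with $t\in\cl T_0$ are linearly independent.
\end{lemma}

\begin{proof} Let $\fr q\mid\fr d$. The spherical line in $\pi_{\fr q}$ is not stable under a uniformizer of $K_{\fr q}$, since this element and $F_{\fr q}^\times U_{\fr q}$ generate $\GL_2(F_{\fr q})$. Taking tensor products, we see that the differentials $\phi_t^*\omega$ with $t\in\cl T_0$ are linearly independent in $\pi$.

It remains to show that a non-zero $f\in\pi^V$ cannot vanish on the component of $Y_V(\C)$ through $x$. The reduced norm identifies the set of components with a ray class group of $F$. The characteristic function of our component is the average of the characters $\epsilon$ of this group, so vanishing would give $\sum_\epsilon\epsilon f=0$. For almost all $\fr q$ the operator $T_{\fr q}$ acts on $\epsilon f$ by $\epsilon(\fr q)a_{\fr q}$. As $E$ has no complex multiplication, $a_{\fr q}\neq0$ for a set of primes of density one (\cite{Se2}). So the eigenvalues of $f$ differ from those of each $\epsilon f$ with $\epsilon\neq1$, and the relation forces $f=0$. \end{proof}

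\begin{prop} \label{progression-prop}
Let $\psi$ be a character of type $j_0\geq1$ which is trivial on $\cl T_0$, and let $\eta$ have type $j_1$ with $1\leq j_1\leq j_0$. Then $\cl L(\eta\psi^k)\neq0$ for some $k\geq0$.
\end{prop}

\begin{proof} First note that $\ker(\psi)=\cl T_0$. Indeed, if $\psi(t)=1$ and $t^h=\alpha$ in $\cl T$ then $\lambda(\alpha)$ is a root of unity, so $t^h$ has trivial component at every split prime.

The values of $\psi$ have absolute value $1$, so the function
\[ \Phi(w):=\sum_{i=1}^h\ \sum_{\rho^{j_0}=\psi(t_i)^{-1}}\eta(t_i)^{-1}\rho^{-j_1}I_{t_i}(\rho w)=j_0\sum_{k\geq0}\cl L(\eta\psi^k)w^{j_1+kj_0} \]
is holomorphic on $\cl H$. Suppose that $\Phi=0$.

Regard each $\rho$ as a rotation about $\tau$. Let $\Gamma\subset\PSL_2(\R)$ be the lattice uniformizing the component of $Y_{V_0}$ through $x$. The differential of $I_{t_i}(\rho w)$ is invariant under $\rho^{-1}\Gamma\rho$. The commensurator of $\Gamma$ consists of the elements of $\PSL_2(\R)$ that come from $B^\times$ (\cite{Bo}), and those among them that fix $\tau$ come from $K^\times$. Hence the lattices attached to $\rho$ and $\rho'$ are commensurable if and only if $\rho/\rho'\in\lambda(K^\times)$.

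Group the terms of $d\Phi$ by commensurability classes. By Proposition \ref{app-prop} each partial sum vanishes, in particular the one over $\rho\in\lambda(K^\times)$. If $\rho=\lambda(\alpha)$ then the condition on $\rho$ reads $\psi(\alpha t_i)=1$, and by \eqref{equivariance} the corresponding term is $\eta(\alpha t_i)^{-1}I_{\alpha t_i}(w)$. The map $(i,\lambda(\alpha))\mapsto\alpha t_i$ is onto $\cl T$, with finite fibers of constant size. We conclude that
\[ \sum_{t\in\cl T_0}\eta(t)^{-1}I_t=0, \]
which contradicts Lemma \ref{genus-lemma}. \end{proof}

\subsection{$p$-adic interpolation}

The following weak bound is all that we shall need.

\begin{prop} \label{sparse-prop}
For $J\geq2$ there are $O(\log J)$ characters $\eta$, of type between $1$ and $J$, such that $\cl L(\eta)=0$.
\end{prop}

\begin{proof} Fix a prime $\fr p$ of $F$ which satisfies Assumption \ref{ass2}, splits in $K$ and has prime norm $p$. We apply Section \ref{reduction-sec} to $\fr p$. Let $T$ be the standard coordinate on the formal torus in part $2$ of Theorem \ref{carayol}. The element $\alpha_0$ acts by $1+T\mapsto(1+T)^u$ with $u\equiv\lambda(\alpha_0)\not\equiv1\pmod p$, so its fixed point $x$ is the origin. A linearizing coordinate is unique up to scaling, hence $w=\Omega_p\log(1+T)$ with $\Omega_p\in\W^\times$.

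By the N\'eron property, $\phi_{t_i}^*\omega$ is integral. It is therefore of the form $\bigl(\int_{\Z_p}(1+T)^s\,d\mu_i(s)\bigr)\,dT/(1+T)$ for a $\W$-valued measure $\mu_i$, and
\begin{equation} \label{moments}
\Omega_p^j\,j!\,b_j(t_i)=\int_{\Z_p}s^{j-1}\,d\mu_i(s).
\end{equation}

Let $\psi$ be the $2h(p-1)$-th power of a character of positive type. It is trivial on $\cl T_0$, its type $j_0$ is divisible by $p-1$, and $\psi(t_i)\in1+p\Z_p$ for all $i$. Each character of positive type can be written as $\eta\psi^k$ with $k\geq0$ and $\eta$ of type $j_1\in[1,j_0]$. There are finitely many such $\eta$, so we may fix one. For $a\geq0$ set
\[ A_a(k):=\sum_{i=1}^h\eta(t_i)^{-1}\psi(t_i)^{-k}\int_{p^a\Z_p^\times}(s/p^a)^{j_1-1+kj_0}\,d\mu_i(s). \]
This is a power series in $k$ which converges on the closed unit disc and is bounded by $1$ there. For $k\geq1$ and $j=j_1+kj_0$, formula \eqref{moments} yields
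\[ \Omega_p^j\,j!\,\cl L(\eta\psi^k)=\sum_{a\geq0}p^{a(j-1)}A_a(k). \]
Proposition \ref{progression-prop}, applied to $\psi^2$ and $\eta\psi$, shows that the left-hand side is non-zero for some $k\geq1$. So there is a least $a$ for which $A_a$ is not identically zero.

If $k\geq1$ and $\cl L(\eta\psi^k)=0$ then $|A_a(k)|\leq p^{1-j}\leq p^{-k}$. By Weierstrass preparation, for large $k$ this forces $|k-\kappa|\leq p^{-\delta k}$, where $\delta>0$ is a constant and $\kappa$ is one of the finitely many zeros of $A_a$. Two such integers $k<k'$ attached to the same $\kappa$ satisfy $k'-k\geq p^{\delta k}$, so $k'\geq2k$ once $k$ is large. The bound follows. \end{proof}

\section{An explicit reciprocity law}

In this section $\fl$ is any prime satisfying Assumption \ref{ass2}. The order of $G_\fl$ divides $he$, so it is prime to $\ell$ and the characters of $G_\fl$ take values in $\W$.

\subsection{Congruences between characters}

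Let $\cl G\subset\widehat K^\times$ be the subgroup of id\`eles trivial at $\fl$. Modulo $\cl G\cap\widehat F^\times\widehat{\cl O}_K^\times$, each element of $\cl G$ has the form $t_i\alpha^\fl$ with $\alpha\in K_{(\fl)}^\times$. If $\eta$ has type $j$ then $\eta(\alpha^\fl)=\lambda(\alpha)^j$; since $\ell\nmid h$, it follows that $\eta(\cl G)\subset\W^\times$. For a character $\chi$ of $G_\fl$ we write $\chi\equiv\eta$ if
\[ \chi(t)\equiv\eta(t)\pmod{\ell\W}\qquad\text{for all $t\in\cl G$}. \]

\begin{lemma} \label{lift-lemma}
Let $\chi$ have conductor $\fl$ and order at least $q/M$. There are a Galois conjugate $\chi'$ of $\chi$ and a character $\eta$ of type $m$, with $1\leq m\leq2hM$, such that $\chi'\equiv\eta$.
\end{lemma}

\begin{proof} The map $\alpha\mapsto\chi(\alpha^\fl)=\chi(\alpha_\fl)^{-1}$ is a character of $\Delta$; write its order as $e/m$. The order of $\chi$ divides $he/m$, so $m\leq heM/q\leq2hM$. The reduction of $\lambda^m$ is also a character of order $e/m$ of the cyclic group $\Delta$. Hence some conjugate $\chi'$ of $\chi$ satisfies $\chi'(\alpha^\fl)\equiv\lambda(\alpha)^m$ for all $\alpha\in K_{(\fl)}^\times$.

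An element of the kernel of $K^\times/F^\times\rightarrow\cl T$ is represented by some $\alpha\in K_{(\fl)}^\times$ with $\chi'(\alpha^\fl)=1$. Then $\lambda(\alpha)^m\in\mu_K$ is congruent to $1$, so it equals $1$. Thus there exists a character $\eta$ of type $m$. The reduction of $\chi'\eta^{-1}|_{\cl G}$ factors through $G_1$, and we multiply $\eta$ by its Teichm\"uller lift. \end{proof}

\subsection{The reciprocity law}

Fix $j$ with $1\leq j\leq\ell-2$; in particular $j<e$. Let $\widehat E$ be the formal group of $E$ at $\fl$ and let $\log_\omega$ be its logarithm, normalized by $d\log_\omega=\omega$. The coefficients of $\log_\omega$ are integral in degrees less than $\ell$, so truncation in degree $j$ defines a homomorphism
\[ \log_j:\widehat E(\fr m)\longrightarrow\fr m/\fr m^{j+1}. \]
Let $E_1\subset E(H_\fl)$ be the kernel of reduction at our place above $\fl$. Then $E_1\subset\widehat E(\fr m)$, and we extend $\log_j$ by $\W$-linearity to the submodule $E_1\otimes\W$ of $E(H_\fl)\otimes\W$.

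Let $w_j(z)$ be the truncation of $w$ in degree $j$. By Lemma \ref{integral-lemma} and Proposition \ref{uniformizer-prop}, $\varpi:=w_j(z(y))$ is a uniformizer of $\cl V$. Finally, put $\nu:=he/\#G_\fl$. The field $H_\fl$ is Galois over $F$, so the element $\sigma$ of Theorem \ref{carayol} acts on the first factor of $E(H_\fl)\otimes\W$.

\begin{teo} \label{rec-law}
Let $\chi$ be a character of $G_\fl$ and suppose that $\chi\equiv\eta$ with $\eta$ of type $j$. Then $\sigma(P_\chi)\in E_1\otimes\W$ and
\[ \nu\log_j\bigl(\sigma(P_\chi)\bigr)\equiv e\,\cl L(\eta)\,\varpi^j\pmod{\fr m^{j+1}}. \]
\end{teo}

\begin{proof} Let $t\in\cl G$. By the N\'eron property, $\phi_t$ extends to the smooth models. On the residue disc of $x$ the map $\phi_t-\phi_t(x)$ is thus given by a series $s_t(z)\in z\W[[z]]$ with values in $\widehat E$, and $\log_\omega(s_t(z))=I_t(w)$ as formal power series. Comparing terms of degree at most $j$, we find that $b_1(t),\dots,b_j(t)\in\W$ and that
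\begin{equation} \label{jet}
\log_j\bigl(\phi_t(y)-\phi_t(x)\bigr)\equiv\sum_{k=1}^jb_k(t)\varpi^k\pmod{\fr m^{j+1}}.
\end{equation}

Put $g:=\alpha_0^\fl$. The $he$ id\`eles $t_ig^a$ with $0\leq a<e$ represent each element of $G_\fl$ exactly $\nu$ times. Since $\phi_t$ is defined over $F$ and invariant under the centre, $\phi_t(y)=\sigma\bigl(\phi([\tau,t\gamma_1])\bigr)$. Furthermore, $\phi_{t_ig^a}(x)$ does not depend on $a$, while $\chi(g)\equiv\lambda(\alpha_0)^j$ is a non-trivial $e$-th root of unity. Therefore
\[ \nu\,\sigma(P_\chi)=\sum_{i,a}\bigl(\phi_{t_ig^a}(y)-\phi_{t_ig^a}(x)\bigr)\otimes\chi(t_ig^a)^{-1}. \]
As $\ell\nmid\nu$, this shows that $\sigma(P_\chi)\in E_1\otimes\W$. By \eqref{equivariance} and \eqref{jet},
\[ \nu\log_j\bigl(\sigma(P_\chi)\bigr)\equiv\sum_{k=1}^j\varpi^k\Big(\sum_{i=1}^h\chi(t_i)^{-1}b_k(t_i)\Big)\Big(\sum_{a=0}^{e-1}\bigl(\chi(g)^{-1}\lambda(\alpha_0)^k\bigr)^a\Big). \]
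Both inner sums lie in $\W$, and they may be computed modulo $\ell$ because $\ell\in\fr m^{j+1}$. The second one is congruent to $\sum_a\lambda(\alpha_0)^{(k-j)a}$, hence to $0$ if $k<j$ and to $e$ if $k=j$. For $k=j$ the first one is congruent to $\cl L(\eta)$. \end{proof}

The $\W$-module $E(H_\fl)\otimes\W$ is free by condition $3$ in Assumption \ref{ass2}. We call $P_\chi$ \emph{primitive} if its image in this module is not divisible by $\ell$. A primitive $P_\chi$ is not torsion.

\begin{coro} \label{primitive-coro}
Suppose that $\chi\equiv\eta$ with $\eta$ of type $j$, $1\leq j\leq\ell-2$. If $\ell$ does not divide $\cl L(\eta)$ then $P_\chi$ is primitive.
\end{coro}

\begin{proof} Suppose that $\sigma(P_\chi)=\ell Q$. Inertia at $\fl$ acts on $\sigma(P_\chi)$, hence on $Q$, through a non-trivial character of order prime to $\ell$. So $Q$ is a unit multiple of $(\delta-1)Q$ for some $\delta$ in the inertia group, and $Q\in E_1\otimes\W$. Then $\log_j(\sigma(P_\chi))=\ell\log_j(Q)=0$. But $e\,\cl L(\eta)$ is a unit of $\W$, so this contradicts Theorem \ref{rec-law}. \end{proof}

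\section{Bounding the exceptional set}

\subsection{Proof of the main result}

Call $\fl$ \emph{$M$-regular} if it satisfies Assumption \ref{ass2} and each character $\chi$ of conductor $\fl$ and order at least $\Nm\fl/M$ has a Galois conjugate $\chi'$ with $P_{\chi'}$ primitive. In that case $P_\chi$ is not torsion, and \eqref{rank-one} holds for $\chi$ by Theorem \ref{GZK}. So Theorem \ref{main} is contained in the next statement.

\begin{teo} \label{regular-teo}
For $M\geq1$ and $X\geq3$ there are $O\bigl(M^2(\log X)^4\bigr)$ primes $\fl$ with $\Nm\fl\leq X$ that are not $M$-regular.
\end{teo}

\begin{proof} We may suppose that $M\leq X$ and disregard the finitely many primes violating Assumption \ref{ass2}. Put
\[ Z:=C_1(\log X)^2,\qquad J:=2hMZ, \]
where $C_1$ is a large constant. Only $O(J)$ primes $\fl$ have residue characteristic $\ell<J+2$, and we disregard these too.

Let $\fl$ be one of the remaining primes that are not $M$-regular. There is a character $\chi$ of conductor $\fl$ and order at least $\Nm\fl/M$ none of whose conjugates has a primitive Heegner point. By Lemma \ref{lift-lemma} we may assume that $\chi\equiv\eta$ with $\eta$ of type $m\leq2hM$.

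Now let $u$ run over the prime numbers up to $Z$. At most $O(\log X)$ of them divide $\#G_\fl$. The characters $\eta^u$ are distinct and have type at most $J$, so Proposition \ref{sparse-prop} shows that $\cl L(\eta^u)=0$ for at most $O(\log J)=O(\log X+\log Z)$ values of $u$. On the other hand, the number of primes up to $Z$ is $\gg Z/\log Z$. If $C_1$ is large enough, we can therefore find $u$ with
\[ u\nmid\#G_\fl,\qquad\cl L(\eta^u)\neq0. \]
The character $\chi^u$ is a conjugate of $\chi$, it satisfies $\chi^u\equiv\eta^u$, and $mu\leq J\leq\ell-2$. Since $P_{\chi^u}$ is not primitive, Corollary \ref{primitive-coro} implies that $\ell$ divides $\cl L(\eta^u)$.

Thus $\ell$ divides one of the non-zero numbers $\cl L(\eta')$ with $\eta'$ of type between $1$ and $J$. This list of numbers is independent of $\fl$ and has at most $hJ$ members. By Proposition \ref{divisors-prop}, each member has $O(J)$ prime divisors. Finally, at most $[F:\Q]$ primes of $F$ lie above a given $\ell$. So there are $O(J^2)$ possibilities for $\fl$. \end{proof}

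\subsection{Applications}

We now derive the two remaining statements of the introduction.

\begin{proof}[Proof of Theorem \ref{rank-intro}] Put $\varepsilon':=2\varepsilon/3$ and apply Theorem \ref{main} with $M=X^{1/2-\varepsilon'}$. For all but $O_\varepsilon(X^{1-\varepsilon})$ primes $\fl$ of norm $q\leq X$, each character of $G_\fl$ of order at least $q^{1/2+\varepsilon'}$ has conductor $\fl$ and contributes exactly $1$ to both ranks.

Let $n<q^{1/2+\varepsilon'}$ be a divisor of $\#G_\fl$. The group $G_\fl$ has a cyclic subgroup of index $h$, so it has at most $hn$ characters of order dividing $n$. By Jensen's formula, each of them contributes $O(\log q)$ to the analytic rank (see \cite[Proposition 5.7]{IK}). Their total contribution to the algebraic rank is $\rank E(L_n)$, where $L_n\subset H_\fl$ is the field that they cut out.

The extension $L_n/K$ has degree at most $hn$, is unramified outside $\fl$ and is tamely ramified at $\fl$. So $L_n(E[2])$ has degree $O(n)$, and the logarithms of its discriminant and of its class number are $O(n\log q)$. A $2$-descent over this field gives $\rank E(L_n)=O(n\log q)$.

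Finally, $\#G_\fl$ has $O_\varepsilon(q^{\varepsilon/4})$ divisors. Summing over $n$, the number of characters of order less than $q^{1/2+\varepsilon'}$ and their contributions to both ranks are all $O_\varepsilon(q^{1/2+\varepsilon})$. \end{proof}

\begin{proof}[Proof of Theorem \ref{tower-intro}] The primes of ordinary reduction for $E$ have density one (\cite{Se2}). By Theorem \ref{regular-teo}, so do the primes $\fl$ that are $\Nm\fl^{1/2-\varepsilon}$-regular. Let $\fl$ have both properties and norm $q>h^2$.

A character as in the statement can be written as $\chi\xi$, where $\chi$ has conductor $\fl$ and order at least $q^{1/2+\varepsilon}$, and $\xi$ has $\ell$-power order. After a Galois conjugation we may assume that $P_\chi$ is primitive. For $n\geq1$ set
\[ S_n:=\sum_{t\in G_{\fl^n}}\phi([\tau,t\gamma_n])\otimes\chi(t)^{-1}\in E(H_{\fl^n})\otimes\W, \]
so that $S_1=P_\chi$. The kernel of $G_{\fl^{n+1}}\rightarrow G_{\fl^n}$ is $\widehat{\cl O}_{\fl^n}^\times/\widehat{\cl O}_{\fl^{n+1}}^\times$, because $\ell\nmid\#\mu_K$. This group permutes simply transitively the $q$ neighbours of the $n$-th vertex of our half-line other than the $(n-1)$-st. Since $E(K^{\rm ab})$ has no $\ell$-torsion, the relation $T_\fl\phi=a_\fl\phi$ gives
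\[ S_{n+1}=a_\fl S_n-\sum_{t\in G_{\fl^n}}\phi([\tau,t\gamma_{n-1}])\otimes\chi(t)^{-1}. \]
The last sum is $0$ for $n=1$, as $\chi$ is ramified, and is $qS_{n-1}$ for $n\geq2$. Since $\ell\nmid a_\fl$, every $S_n$ is a unit multiple of $P_\chi$.

Let $\fl^n$ be the conductor of $\chi\xi$. The map $E(H_\fl)/\ell\rightarrow E(H_{\fl^n})/\ell$ is injective, again because there is no $\ell$-torsion. So $S_n$ is not divisible by $\ell$. But $P_{\chi\xi}\equiv S_n$ modulo the maximal ideal of $\W[\xi]$. Hence $P_{\chi\xi}$ is a non-zero element of the free module $E(H_{\fl^n})\otimes\W[\xi]$, and Theorem \ref{GZK} applies. \end{proof}

\appendix

\section{Differentials and incommensurable lattices}

Here we deduce from Ratner's theorem the independence statement used in Section \ref{nonvanishing-sec}. Put $G:=\PSL_2(\R)$ and let $\fr g$ be its Lie algebra.

\begin{prop} \label{app-prop}
Let $\Gamma_1,\dots,\Gamma_r$ be pairwise incommensurable lattices in $G$, and let $f_a$ be a $\Gamma_a$-invariant holomorphic differential on $\cl H$ for $a=1,\dots,r$. If $f_1+\dots+f_r=0$ then $f_a=0$ for all $a$.
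\end{prop}

\begin{proof} Set $\Gamma:=\prod_a\Gamma_a\subset G^r$. The diagonal copy of $G$ is generated by unipotent elements. By Ratner's orbit closure theorem (\cite{Ra}), the closure of its image in $\Gamma\backslash G^r$ is the image of a closed connected subgroup $S$ which contains the diagonal and in which $S\cap\Gamma$ is a lattice.

The adjoint representation of $G$ is absolutely irreducible, so the Lie algebra of $S$ equals $\fr g\otimes A$ for a subspace $A\subset\R^r$. This subspace contains $(1,\dots,1)$ and is closed under multiplication. Hence $S$ is a product of diagonal copies of $G$, indexed by the blocks of a partition of $\{1,\dots,r\}$.

Suppose that $a\neq b$ lie in the same block. Projection to the $a$-th factor maps $(S\cap\Gamma)\backslash S$ onto $(\Gamma_a\cap\Gamma_b)\backslash G$, which therefore carries a finite invariant measure. Then $\Gamma_a$ and $\Gamma_b$ are commensurable, contrary to our hypothesis. Thus $S=G^r$.

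Fix a non-zero tangent vector $\partial$ at a point of $\cl H$ and put $\tilde f_a(g):=(g^*f_a)(\partial)$, a continuous function on $\Gamma_a\backslash G$. The function $\sum_a\tilde f_a(g_a)$ on $\Gamma\backslash G^r$ vanishes on the diagonal, hence everywhere. So each $\tilde f_a$ is constant. It also transforms by a non-trivial character under rotations about the chosen point, so it is zero. \end{proof}

\end{document}
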